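\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand\res{\mathop{\hbox{\vrule height 7pt width .5pt depth 0pt
\vrule height .5pt width 6pt depth 0pt}}\nolimits}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\Lc}{\mathcal L}
\newcommand{\uno}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\spt}{\operatorname{spt}}

\begin{document}

\title[Failure of almost-everywhere regularity in Carnot groups]{Failure of almost-everywhere regularity for perimeter minimizers in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

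\begin{abstract}
We show that De Giorgi's regularity theorem for minimal boundaries does not extend to Carnot groups, even in a purely topological form. In every free Carnot group of sufficiently large rank and step we construct a set that minimizes the horizontal perimeter in a ball and whose boundary fails to be locally contractible near every point of a set of positive perimeter measure. This singular set can carry an arbitrarily large proportion of the perimeter, and the excess can be arbitrarily small.

In the Engel group we construct minimizers, again with arbitrarily small excess, whose normal takes two opposite values near every point of a set of nearly full perimeter measure. Near these points the minimizer is not an intrinsic upper-graph in any horizontal direction.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{\textbf{Introduction}}

De Giorgi's theory of minimal hypersurfaces rests on two theorems. By the first, the reduced boundary of a set of finite perimeter is rectifiable. By the second, the boundary of a set that minimizes the perimeter is smooth wherever it is close enough to a hyperplane, and hence outside a closed set of zero perimeter \cite{DG}. Extending these theorems to Carnot groups has been a main goal of subRiemannian Geometric Measure Theory.

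The first theorem is now known in every Carnot group. This paper is about the second. Minimizers of low regularity have been known for some time, so one does not expect smoothness in general. One may still expect the boundary of a minimizer to be a hypersurface of some kind near almost every point, for instance a H\"older continuous graph. The weakest statement of this type is that it is a topological manifold outside a negligible closed set.

We shall prove that even this is false. The boundary of a minimizer can have infinitely many handles, accumulating on a set that carries nearly all of its perimeter.

\subsection{Setting, terminology, and earlier work}
Let $\G$ be a Carnot group with a scalar product on its first stratum $V_1$, a Haar measure $\vol$, and dilations $\delta_r$. Elements of the Lie algebra are seen as left-invariant vector fields. We write $B_r$ for the open Carnot--Carath\'eodory ball centered at the identity and $\nabla$ for the horizontal gradient. If $E$ has locally finite horizontal perimeter in an open set $\Omega$, we write $D\uno_E=\nu_E|D\uno_E|$ for the distributional horizontal gradient of $\uno_E$, and $P(E;\cdot)=|D\uno_E|$.

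The \emph{boundary} $\partial E$ is always the support of $P(E;\cdot)$. It consists of the points of $\Omega$ all of whose neighborhoods meet both $E$ and its complement in positive volume. In particular it does not depend on the representative of $E$.

\begin{definition}[Minimizer]
A set $E$ of locally finite perimeter in $\Omega$ is a \emph{minimizer} in $\Omega$ if $P(E;U)\le P(E';U)$ whenever $U$ is open and $E\Delta E'\Subset U\Subset\Omega$.
\end{definition}

Rectifiability of the reduced boundary was proved in step $2$ by Franchi, Serapioni and Serra Cassano \cite{FSSC}. After partial results, among them \cite{AKL}, it was recently proved in all Carnot groups by Verzellesi \cite{Ver}, who shows that the blow-up is a vertical half-space at almost every point.

Much less is known about minimizers; see \cite[Section 5]{Monti} for an account of the regularity problem. Their boundaries are Ahlfors regular \cite{Rigot}. In some groups of step $2$, a minimizer with small excess agrees with an intrinsic Lipschitz graph up to a set of small measure \cite{Monti,PSV}. In the first Heisenberg group there are non-smooth minimizing graphs \cite{CHY,Rit,Young}.

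The simplest minimizers are the sets with constant horizontal normal, which are calibrated \cite{BSV}. The groups in which a locally constant normal forces flatness are characterized in \cite{LNPV}. Our starting point is the paper \cite{BL} of Bellettini and Le Donne on the Engel group. They proved that there a set with constant normal is a Euclidean Lipschitz domain. Its boundary may be a discontinuous graph in the direction of the normal, but it is an intrinsic Lipschitz graph in other horizontal directions. In general groups, sets with constant normal can be rougher, but they have a cone property and are contractible \cite{BL2}. These results leave room for a partial regularity theorem saying that a nearly flat minimizer is as regular as a set with constant normal.

\subsection{Overview of results}
Fix a unit vector $Y\in V_1$. Let $q:\G\to\R$ be the homomorphism with $\nabla q=Y$, and let $H=\{q>0\}$ be the vertical half-space with normal $Y$.

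\begin{definition}[Closeness to a half-space]
Let $E$ have locally finite perimeter in $B_2$, and let $A\subset\partial H\cap B_1$ be a Borel set. We say that $E$ is \emph{$\eta$-close to $H$ along $A$} if $D\uno_E\res A=D\uno_H\res A$ and
$$P(E;B_1\setminus A)+P(H;B_1\setminus A)+\vol((E\Delta H)\cap B_2)<\eta .$$
\end{definition}

In this situation $P(E;A)>P(H;B_1)-\eta$. So, for small $\eta$, the set $A$ carries nearly all the perimeter of $E$ in $B_1$. Moreover the excess $\int_{B_1}|\nu_E-Y|^2\,d|D\uno_E|$ is less than $4\eta$.

\begin{definition}[Topological singularity]
A point $p\in\partial E$ is \emph{topologically singular} if no open neighborhood of $p$ in $\partial E$ is locally contractible.
\end{definition}

Near such a point $\partial E$ is neither a topological manifold nor a polyhedron. In particular it is not the graph of a continuous function in any coordinates. Our main result is the following.

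\begin{theorem}\label{thm:free}
There are integers $m_0,s_0$ with the following property. Let $\G$ be the free Carnot group of rank $m\ge m_0$ and step $s\ge s_0$. For every $\eta>0$ there are a minimizer $E$ in $B_2$ and a set $A\subset\partial E$ such that $E$ is $\eta$-close to $H$ along $A$ and every point of $A$ is topologically singular.
\end{theorem}

By \cite{Ver}, the blow-up of $E$ at almost every point of $A$ is $H$. Thus a unique flat tangent does not imply topological regularity.

In the Engel group we show that the intrinsic graph property of \cite{BL} does not pass from zero excess to small excess, even almost everywhere. As in \cite{BL}, the Engel algebra has basis $X_1,\dots,X_4$ with non-trivial brackets $[X_1,X_2]=X_3$ and $[X_1,X_3]=X_4$. We take $X_1,X_2$ orthonormal.

\begin{theorem}\label{thm:engel}
Let $\G$ be the Engel group and $Y=X_2$. For every $\eta>0$ there are a minimizer $E$ in $B_2$ and a set $A\subset\partial E$ such that $E$ is $\eta$-close to $H$ along $A$ and, in every neighborhood of every point of $A$:
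\begin{itemize}
\item[(i)] $\partial E$ contains smooth open pieces with normal $X_2$ and smooth open pieces with normal $-X_2$;
\item[(ii)] for every non-zero $X\in V_1$, the measure $X\uno_E$ takes both signs.
\end{itemize}
Hence, near the points of $A$, the normal has no continuous representative and $E$ is not an intrinsic upper-graph in any horizontal direction.
\end{theorem}

Here is the plan of the proofs. The directions orthogonal to $Y$ generate a subgroup $K$, which in our groups has positive codimension in $\partial H$. We modify $H$ in a thin tube around a coset of $K$ so as to create a defect. Then we repeat this in infinitely many disjoint tubes of small total measure.

In a free group the defect is a handle, and it is forced by two barriers. If $z\in\R^k$ and $k$ is large, the Laplacian acts on functions of $t=|z|^2/2k$ almost as $\partial_t$. The minimal surface equation then becomes a curvature flow, with time $-t$. We choose polynomial vector fields for which this flow is essentially frozen for $t>1$ and pinches off a piece of a graph for $t<1$. The pinching produces the handle. The freezing makes the barriers so close to sets with constant normal, for large $t$, that they can be joined to $H$ inside a thin tube. In the Engel group the defect is a small region where the normal is reversed, and it is built from horizontal segments.

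Several ingredients are borrowed. Viewing a parabolic equation as a limit of elliptic ones is the idea of Ilmanen's elliptic regularization \cite{Ilm}, and doing so by adding many dimensions is the idea of \cite[Section 6]{Per}. We use barriers through sub-calibrations as in \cite{DP}, and we lift polynomial vector fields to a free group as in \cite{Fol}. The equal-angle rule of Section \ref{sec:engel} is that of \cite{CHY,Rit}. The Engel construction starts from a small violation of the differential inequality by which \cite{BL} characterizes constant normal.

We do not estimate $m_0$ and $s_0$, and our results say nothing about groups of step $2$. We do not know whether the topologically singular set can be the whole boundary.

\section{\textbf{Barriers and tubes}}

We use the standard properties of the horizontal perimeter: lower semicontinuity, compactness, the coarea formula (see \cite{GN}), and the inequality
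\begin{equation}\label{submod}
P(E\cup E';U)+P(E\cap E';U)\le P(E;U)+P(E';U).
\end{equation}

\subsection{Minimizers between two barriers}

\begin{lemma}\label{lem:compact}
Let $E$ be a minimizer in $B_2$, let $E'$ have locally finite perimeter, and let $\psi\in C_c^\infty(B_2)$ with $0\le\psi\le1$. Then
\begin{equation}\label{compare}
\int\psi\,d|D\uno_E|\le\int\psi\,d|D\uno_{E'}|+\int_{E\Delta E'}|\nabla\psi|\,d\vol .
\end{equation}
Every sequence of minimizers in $B_2$ has a subsequence that converges in $L^1_{\rm loc}$ to a minimizer.
\end{lemma}

\begin{proof}
Let $u=\psi\uno_{E'}+(1-\psi)\uno_E$ and $\spt\psi\subset U\Subset B_2$. The sets $\{u>c\}$, $0<c<1$, are competitors for $E$, so $P(E;U)\le|Du|(U)$ by the coarea formula. The Leibniz rule gives \eqref{compare}.

Taking $E'=\emptyset$ gives local perimeter bounds, hence compactness. Suppose that minimizers $E_n$ converge to $E$, and let $E'\Delta E\Subset B_2$. Apply \eqref{compare} to $E_n$, with $\psi=1$ near the closure of $E\Delta E'$. In the limit $\int\psi\,d|D\uno_E|\le\int\psi\,d|D\uno_{E'}|$. The two measures agree off the closure of $E\Delta E'$, so $E$ is a minimizer.
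\end{proof}

\begin{lemma}\label{lem:barrier}
Let $S^-\subset S^+$ have finite perimeter in $B_2$. Suppose that, for each sign, there are locally Lipschitz horizontal vector fields $\xi_i^\pm$ on $B_2$ with
$$|\xi_i^\pm|\le1,\qquad \mp\dv\xi_i^\pm\ge0,\qquad \lim_{i\to\infty}\xi_i^\pm=\nu_{S^\pm}\quad P(S^\pm;\cdot)\text{-a.e.}$$
Then there is a minimizer $E$ in $B_2$ with $S^-\subset E\subset S^+$.
\end{lemma}

\begin{proof}
All perimeters are taken in $B_2$. Suppose that $E'$ has finite perimeter and $S^-\setminus E'\Subset B_2$. Then
$$\int\langle\xi_i^-,D\uno_{S^-}\rangle-\int\langle\xi_i^-,D\uno_{S^-\cap E'}\rangle=-\int_{S^-\setminus E'}\dv\xi_i^-\,d\vol\le0 .$$
Letting $i\to\infty$ gives $P(S^-)\le P(S^-\cap E')$, so $P(E'\cup S^-)\le P(E')$ by \eqref{submod}. In the same way $P(E'\cap S^+)\le P(E')$ if $E'\setminus S^+\Subset B_2$.

Let $E$ have least perimeter among the sets between $S^-$ and $S^+$. If $E'\Delta E\Subset B_2$, then $P(E)\le P((E'\cup S^-)\cap S^+)\le P(E')$.
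\end{proof}

Our barriers will be superlevel sets of smooth functions $F$. Let $\Delta$ be the sum of the squares of an orthonormal basis of $V_1$. For a unit vector $e\in V_1$ put
$$\Lc_eF=\Delta F-e(eF).$$
We call $e$ \emph{admissible} at a point if $\nabla F=|\nabla F|e$ there. Where $\nabla F=0$, every unit vector is admissible. Elsewhere only one is, and for it $\Lc_eF=|\nabla F|\dv(\nabla F/|\nabla F|)$.

\subsection{Packing thin tubes}
Let $K\subset\partial H$ be the connected subgroup whose Lie algebra is generated by the orthogonal complement of $Y$ in $V_1$. A \emph{tube} is the preimage in $\G$ of a compact neighborhood of the base point of $\G/K$. A sequence of tubes \emph{shrinks} if these neighborhoods are eventually contained in any given neighborhood of the base point. Note that $pH=H$ for $p\in\partial H$.

\begin{lemma}\label{lem:pack}
Assume $\dim K<\dim\partial H$. Let $T_n$ be a shrinking sequence of tubes and $0<\eta<P(H;B_1)$. There are points $p_j\in\partial H\cap B_1$, indices $n_j\to\infty$, and a Borel set $A\subset\partial H\cap B_1$ such that:
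\begin{itemize}
\item[(i)] the sets $T^j=p_jT_{n_j}$ have pairwise disjoint neighborhoods;
\item[(ii)] every point of $A$ is the limit of a subsequence of $(p_j)$;
\item[(iii)] every minimizer in $B_2$ that agrees with $H$ outside $\bigcup_jT^j$ is $\eta$-close to $H$ along $A$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $P(H;B_r)$ is continuous in $r$, we can fix $\psi\in C_c^\infty(B_2)$ with $0\le\psi\le1$, $\psi=1$ on $B_1$, and $\int\psi\,d|D\uno_H|<P(H;B_1)+\eta/4$.

We choose disjoint translated tubes $\tilde T^j$ by running through a countable base of open subsets of $\partial H\cap B_1$. If the current open set is covered by the tubes already chosen, we skip it. Otherwise we pick a point $p_j$ of it outside those tubes. The coset $p_jK$ misses them, and it is negligible both for $\vol$ and for $P(H;\cdot)$. So for large $n$ the set $\tilde T^j=p_jT_n$ misses them too, and
$$P(H;\tilde T^j\cap B_2)+(1+\max|\nabla\psi|)\vol(\tilde T^j\cap B_2)<2^{-j-2}\eta .$$
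Take $n_j\ge j$ so large that $T^j$ lies in the interior of $\tilde T^j$. Put $A=(\partial H\cap B_1)\setminus\bigcup_j\tilde T^j$. This set is not empty and contains no $p_j$. A basic open set that meets $A$ is never skipped. Hence (i) and (ii) hold.

Let $E$ be as in (iii), and put $u=\uno_E-\uno_H$. The function $u\uno_{T^j}$ equals $u$ near $T^j$ and vanishes off $T^j$, so its gradient is $Du\res T^j$. Summing over $j$ shows that $Du$ is concentrated on $\bigcup_jT^j$. Therefore $D\uno_E\res A=D\uno_H\res A$. By \eqref{compare} with $E'=H$,
$$P(E;B_1\setminus A)\le P(H;B_1\setminus A)+\eta/4+\max|\nabla\psi|\,\vol((E\Delta H)\cap B_2),$$
and (iii) follows.
\end{proof}

\section{\textbf{A neck pinch in a polynomial model}}\label{sec:model}

\subsection{The vector fields and the barriers}
Let $M\ge2$ and $k$ be positive integers. On $\R^k\times\R\times\R^2$, with coordinates $(z,x,y)$, put
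$$t=\frac{|z|^2}{2k},\qquad h=t^M,$$
and consider the vector fields
\begin{equation}\label{fields}
X_i=\partial_{z_i},\qquad V=x\partial_{y_1}+h\partial_x,\qquad Y=hV+W,\quad\text{where } W=x\partial_{y_2}.
\end{equation}
The operators $\nabla$ and $\Lc_e$ are defined by treating $X_1,\dots,X_k,V,Y$ as an orthonormal basis. We write $\nabla_z=(X_1,\dots,X_k)$ and $\nabla'=(V,Y)$, and we split $e=e_z+e'$ accordingly. Note that $V$ and $Y$ annihilate functions of $t$, and that
\begin{equation}\label{tder}
X_iX_jt=\delta_{ij}/k,\qquad|\nabla t|^2=2t/k .
\end{equation}

Fix $b\in C_c^\infty(\R)$ with $b\ge0$, $b'\ge-1/2$, and $b=3$ on $[0,3]$. Fix a smooth non-increasing function $\theta$ with $\theta=1$ on $(-\infty,1/2]$, $\theta>0$ on $(-\infty,1)$, and $\theta=0$ on $[1,\infty)$.

Let $C_0\ge1$ be a large absolute constant, and put $\sigma=1/(16C_0)$. Choose smooth functions $\tau$ and $\eps$ on $[0,\infty)$ such that
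\begin{itemize}
\item $-1\le\tau'\le0$, $\tau'=-1$ on $[0,1-\sigma]$, and $\tau=0$ on $[1,\infty)$;
\item $0<\eps\le1/4$, $\eps'<0$, $|\eps'|\ge C_0$ on $[1-\sigma,1+\sigma]$, and $\eps$ is a multiple of $1/t$ for $t\ge2$.
\end{itemize}
In particular $1/2\le\tau(0)\le1$. Next $M$ will be taken large, and then $k$ large. The letter $C$ denotes constants that depend only on $b$ and $\theta$, and not on $C_0$. Constants $C_*$ may also depend on $\tau,\eps,M$, but not on $k$. For large $M$ we have
\begin{equation}\label{epsbounds}
|\eps'|\ge\frac{C_0}{h}\ \text{ for }t\ge1,\qquad \frac1{1+h}+t|\eps''|\le C_*|\eps'|,\qquad t|\eps'|\le C_* .
\end{equation}

With $c_+=2$, $c_-=4$, and $0\le\lambda\le1$, define
$$g^\pm=b(x)\,\theta\big(|y|^2+c_\pm x^2\tau(t)\big),\qquad f_\lambda^\pm=x-2+\lambda g^\pm\pm\eps(t).$$
Then $g^-\le g^+$. Both functions vanish for $(x,y)$ outside a fixed compact set. Their first derivative in $t$, and their derivatives of order at most two in $(x,y)$, are bounded by $C$. For $t\ge1$ they do not depend on $t$, and $\partial_xf^\pm_\lambda\ge1/2$. Hence there is $h_0\ge1$, depending only on $b$ and $\theta$, such that
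\begin{equation}\label{h0}
h/4\le Vf^\pm_\lambda\le Ch\quad\text{and}\quad Yf^\pm_\lambda\ge h^2/6\qquad\text{where }h\ge h_0 .
\end{equation}

For $t\ge1$, the set $\{f_1^\pm>0\}$ is an upper-graph in the direction $x$, with a finger that reaches below $x=0$. At $t=0$ the finger has been cut at $x=1$.

\subsection{The inequality for bounded time}

\begin{lemma}\label{lem:model}
If $C_0$, $M$, $k$ are large, in this order, then $\mp\Lc_ef^\pm_\lambda>0$ on $\{h\le h_0\}$, for all $\lambda\in[0,1]$ and all admissible $e$.
\end{lemma}

\begin{proof}
We omit the indices of $f$ and $g$. Take $M$ so large that $h\le h_0$ implies $t\le1+\sigma$. By \eqref{tder}, on this set $|\nabla_zf|\le C_*k^{-1/2}$ and
$$|\Lc_ef-(\pm\eps'+Q)|\le C_*k^{-1/2},\qquad Q:=\lambda\big(\partial_tg+(VV+YY-e'e')g\big).$$
If $e$ is admissible, then $\nabla'f$ differs from $|\nabla'f|e'$ by at most $|\nabla_zf|$. Both $Q$ and $\nabla' f$ are continuous functions of $(\lambda,t,x,y,e')$ that do not depend on $k$, and $Q=0$ for $(x,y)$ outside a compact set. By compactness it is therefore enough to prove that
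\begin{equation}\label{goal}
|\eps'|\mp Q>0\qquad\text{whenever }\ |e'|\le1\ \text{ and }\ \nabla'f=|\nabla'f|e' .
\end{equation}
For $t\ge1-\sigma$ this holds if $C_0$ is large, because $|Q|\le C$.

Let $t\le1-\sigma$. Here $|\eps'|$ has a positive lower bound independent of $M$, while $h\le(1-\sigma)^M$. Regard $h$ as an independent parameter in $V$ and $Y$. By compactness again, \eqref{goal} holds for large $M$ if, under the same conditions on $e'$, we have $\mp Q\ge0$ for $h=0$.

For $h=0$ we have $V=x\partial_{y_1}$, $Y=x\partial_{y_2}$, and $\nabla'f=2\lambda xb\,\theta'y$. Since $\tau'=-1$,
$$Q=\lambda x^2b\,\theta'\cdot\big(4-2|e'|^2-c_\pm\big)+4\lambda x^2b\,\theta''\cdot\big(|y|^2-\langle e',y\rangle^2\big).$$
The second term vanishes. Indeed, if $\nabla'f\ne0$, then $e'$ is a unit vector parallel to $y$. If $\nabla'f=0$, then $\lambda xb=0$, or $y=0$, or $\theta'=0$; in the last case $\theta''=0$, because $\theta'\le0$ everywhere. The first term is non-negative for $c_-=4$ and non-positive for $c_+=2$.
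\end{proof}

\section{\textbf{Minimizers with handles in free groups}}

\subsection{Lifting the model}
Give $z_i$ weight $1$, $x$ weight $4M+1$, and $y_1,y_2$ weight $6M+2$. Each of $X_i,V,Y$ lowers the weighted degree of polynomials by at least one. So these fields generate a nilpotent Lie algebra of step at most $s_0:=6M+2$, whatever $k$ is. The elements of this algebra are complete, since their flows solve triangular systems.

Let $\G$ be the free Carnot group of rank $k+2$ and step $s\ge s_0$, with orthonormal generators again called $X_1,\dots,X_k,V,Y$. The homomorphism that sends the generators to the fields \eqref{fields} integrates to a right action of $\G$ on $\R^{k+3}$. By composing with the orbit map of the origin, we regard $z,x,y$ as smooth functions on $\G$. The generators act on them according to \eqref{fields}. On $\G$ we put $W=Y-hV$.

Let $R$ be a large parameter, chosen last. The symbols $\lesssim$ and $o(1)$ refer to $R\to\infty$. They are uniform on $\bar B_{3R}$, but may depend on all the previous choices. Integrating along horizontal curves gives
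\begin{equation}\label{growth}
|z|\le3R,\qquad h\lesssim R^{2M},\qquad|x|\lesssim R^{4M+1}\qquad\text{on }\bar B_{3R}.
\end{equation}

The subgroup $K$ is generated by $X_1,\dots,X_k,V$. In this section $U$ stands for any one of these fields. A function is \emph{$K$-invariant} if it is constant on each coset $pK$, and then it is annihilated by every $U$. An example is $q$.

\begin{lemma}\label{lem:rho}
Let $\ell=2\cdot s!$. For each $R\ge1$ there is a $K$-invariant function $\rho\ge|q|$, vanishing exactly on $K$, such that $\rho^\ell$ is smooth and, on $\bar B_{3R}\setminus K$,
$$|Y\rho|\lesssim1,\qquad|YY\rho|\lesssim1/\rho,\qquad|UY\rho|\le o(1)/R,\qquad qY\rho\ge-o(1)\rho .$$
The sets $T_R=\delta_{1/R}\{\rho\le R^{3/4}\}$ are tubes, and they shrink as $R\to\infty$.
\end{lemma}

\begin{proof}
The free nilpotent Lie algebra has a grading $\bigoplus_j\mathfrak g^j$ by the number of occurrences of $Y$ in a bracket, and $\mathfrak g^0$ is the Lie algebra of $K$. Let $N=\exp(\bigoplus_{j\ge1}\mathfrak g^j)$. Every point is uniquely $p=n\kappa$ with $n\in N$ and $\kappa\in K$, so $\G/K\cong N$. Take exponential coordinates $n_a$ on $N$ adapted to the grading, of degrees $d_a$, and put
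$$\psi(n\kappa)=\Big(\sum_an_a^{\ell/d_a}\Big)^{1/\ell}.$$
At $n\kappa\notin K$ we have
$$Y\psi=(\Ad_\kappa Y)\psi(n),\quad YY\psi=(\Ad_\kappa Y)^2\psi(n),\quad UY\psi=(\Ad_\kappa[U,Y])\psi(n).$$
The fields on the right belong to $\mathfrak g^1$, and $\psi$ is homogeneous of degree one for the dilations of $N$ given by the grading. Hence $Y\psi$, $UY\psi$, and $\psi\,YY\psi$ are bounded on $\bar B_3\setminus K$.

The function $r=R^{7/8}\psi\circ\delta_{1/R}$ therefore satisfies $|Yr|\lesssim R^{-1/8}$, $|UYr|\lesssim R^{-9/8}$, and $|YYr|\lesssim1/r$. Put $\rho=(q^\ell+r^\ell)^{1/\ell}$. The four estimates follow from
$$Y\rho=(q/\rho)^{\ell-1}+(r/\rho)^{\ell-1}Yr .$$
Finally, $T_R\subset\{\psi\le R^{-1/8}\}$.
\end{proof}

\subsection{Barriers in a thin tube}
Fix a multiple $L$ of $\ell$ with $L\ge16M+8$. Define the smooth $K$-invariant functions
$$\omega=\theta(\rho/R^{1/4}),\qquad w=(\rho/R^{1/2})^L,\qquad\chi=\theta(\rho/R^{3/4}).$$
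Our barriers are
\begin{equation}\label{barriers}
F^\pm=qw+\chi\cdot\big(x-2+\omega g^\pm\pm\eps(t)(1+w)\big).
\end{equation}
Clearly $F^-\le F^+$. As $\rho$ grows, first the finger is withdrawn, then $qw$ becomes the dominant term, and finally the other terms are cut off.

We allow a constant in $[0,1/4]$ to be added to $\eps$. Only the derivatives of $\eps$ and the bound $0<\eps\le1/2$ are used below, so all estimates are uniform in this constant.

\begin{proposition}\label{prop:barriers}
Let $C_0,M,k$ be large, in this order and independently of $s$. For all large $R$, and a suitable choice of the added constant, the following hold on $\bar B_{3R}$.
\begin{itemize}
\item[(i)] Where $\rho\ge R^{3/4}$, the function $F^\pm$ has the sign of $q$, the vector $\nabla F^\pm$ is a multiple of $Y$, and $YF^\pm\ge1$.
\item[(ii)] Where $\rho<R^{3/4}$, we have $\mp\Lc_eF^\pm>0$ for all admissible $e$.
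\item[(iii)] The differential of $F^\pm$ does not vanish on $\{F^\pm=0\}$.
\end{itemize}
\end{proposition}

\begin{proof}
We omit the superscripts. Lemma \ref{lem:rho} gives
\begin{equation}\label{wder}
|Yw|\lesssim\frac w\rho,\qquad|YYw|\lesssim\frac w{\rho^2},\qquad|UYw|\le o(1)\frac{w}{R\rho}.
\end{equation}
The same bounds hold for the derivatives of $\omega$ and $\chi$, with $1$ in place of $w$ on the right. Moreover
\begin{equation}\label{qw}
Y(qw)\ge(1-o(1))w,\qquad|YY(qw)|\lesssim\frac w\rho,\qquad|UY(qw)|\le o(1)\frac wR .
\end{equation}
Where $\rho\ge R^{3/4}$ we have $F=qw$, and (i) follows. Where $\rho\le R^{1/4}$ we have $\chi=1$, and $w$, $w/\rho$, $w/\rho^2$ are all $o(1)$. We prove (ii) in three regions.

\medskip
\emph{Region 1: $\rho\le R^{1/4}$ and $h\le h_0$.} At a given point let $\lambda$ be the value of $\omega$. By \eqref{wder}, the first and second horizontal derivatives of $F$ differ from those of $f_\lambda$ by $o(1)$. The latter range over a compact set, since they do not depend on $(x,y)$ when $(x,y)$ is large. The validity of the strict inequality for all admissible $e$ is an open condition on these derivatives. So (ii) follows from Lemma \ref{lem:model}.

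\medskip
In the other two regions the term $\omega g$ does not depend on $t$. Thus
$$\nabla_zF=\mp\mu\nabla t,\qquad\text{where }\ \mu:=|\eps'|\chi(1+w)>0 .$$
We shall see that $YF>0$ there. So $e=\nabla F/|\nabla F|$ and $|e_z|=\mu|\nabla t|/|\nabla F|$. With the coefficients of $e$ frozen at the given point, write $\Lc_eF=I_1-I_2+I_3$, where
$$I_1=\Big(\sum_iX_iX_i-e_ze_z\Big)F,\quad I_2=(e_ze'+e'e_z)F,\quad I_3=(VV+YY-e'e')F .$$
From \eqref{tder}, \eqref{epsbounds}, and \eqref{growth} we get
\begin{equation}\label{small}
\mp I_1\ge\mu\Big(1-\frac{C_*}k\Big),\quad|\eps'||\nabla t|^2\le\frac{C_*}k,\quad h'|\nabla t|^2=\frac{2Mh}k,\quad|\nabla t|\le3R .
\end{equation}
It remains to show that $I_2$ and $I_3$ are small compared with $\mu$.

\medskip
\emph{Region 2: $\rho\le R^{1/4}$ and $h\ge h_0$.} Here $|\eps'|\le\mu\le2|\eps'|$ and
$$VF=h+\omega Vg,\qquad WF=\omega Wg+gY\omega+Y((q\pm\eps)w).$$
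Since $YF=hVF+WF$, the bounds \eqref{h0} and \eqref{wder} give
$$|VF|\le Ch,\qquad|WF|\le C,\qquad YF\ge h^2/8 .$$
We differentiate once more, using $W=Y-hV$ on $Y\omega$ and on $Y((q\pm\eps)w)$. This gives
$$|VVF|\le Ch^2,\qquad|VWF|+|WVF|+|WWF|\le Ch,$$
and so $|YYF|\le Ch^4$. Now $I_3=|e_z|^2(VV+YY)F+e''e''F$, where $e''$ is the rotation of $e'$ by a right angle:
$$e''=\frac{(YF)V-(VF)Y}{|\nabla F|}=\frac{(WF)V-(VF)W}{|\nabla F|}.$$
Freezing the coefficient $h$ in $W$ has no effect, because $Vh=Yh=0$. Therefore
$$|I_3|\le C\mu^2|\nabla t|^2+C\,\frac{h^2+h^3}{h^4}\le\frac{C_*\mu}k+\frac Ch .$$
By \eqref{epsbounds}, the last term is at most $\mu/2$ if $C_0$ is large.

For $I_2$ we have $V\nabla_zF=0$, $|\nabla_zVF|\le Ch'|\nabla t|$, and
$$|\nabla_zWF|+|Y\nabla_zF|\le o(1)\big(R^{-1}+|\eps'||\nabla t|\big).$$
Using $YF=hVF+WF$ and \eqref{small}, we obtain
$$|I_2|\le\frac{8\mu|\nabla t|}{h^2}\Big(Chh'|\nabla t|+o(1)\big(R^{-1}+|\eps'||\nabla t|\big)\Big)\le\mu\Big(\frac{C_*}k+o(1)\Big).$$
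Altogether $\mp\Lc_eF\ge\mu(1/2-C_*/k-o(1))>0$.

\medskip
\emph{Region 3: $R^{1/4}\le\rho<R^{3/4}$.} Here $\omega$ vanishes with all its derivatives, and
$$VF=\chi h,\quad YF=\chi h^2+\Gamma,\quad\Gamma:=Y(qw)+(x-2)Y\chi\pm\eps\,Y(\chi(1+w)).$$
Where $\chi<1$ we have $w\gtrsim R^{4M+2}$, and so $1+h^2+|x|\le w$ by \eqref{growth}. Since $1/\rho=o(1)$, it follows from \eqref{wder} and \eqref{qw} that
\begin{gather*}
\Gamma\ge w/2,\qquad VVF=0,\qquad|VYF|+|YVF|+|YYF|\le o(1)w,\\
V\nabla_zF=0,\qquad|\nabla_z\Gamma|+|Y\nabla_zF|\le o(1)w\big(R^{-1}+|\eps'||\nabla t|\big).
\end{gather*}
In particular $|\nabla F|\ge\max\{\chi h,\ \chi h^2+w/2\}$. By \eqref{small},
\begin{align*}
|I_2|&\le\frac{\mu|\nabla t|}{|\nabla F|}\Big(\chi h'(1+2h)|\nabla t|+o(1)w\big(R^{-1}+|\eps'||\nabla t|\big)\Big)\\
&\le\mu\big(6M/k+o(1)\big).
\end{align*}
Let $e_V=\chi h/|\nabla F|$ be the component of $e$ along $V$. The coefficient of $YYF$ in $I_3$ is $e_V^2+|e_z|^2$, so
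$$|I_3|\le o(1)\,w\,(e_V+|e_z|^2).$$
If $\chi=1$, then $e_V\le\min\{1,1/h\}$. If $\chi<1$, then $e_V\le2\chi h/(1+h^2)$. In both cases $e_V\le3\chi/(1+h)$, so $we_V\le C_*\mu$ by \eqref{epsbounds}.

Next, $w|e_z|^2\le2\mu|\nabla t||e_z|$. For $t\le1$ we have $|\nabla t||e_z|\le2$. For $t\ge1$ we have $|\nabla F|\ge(1+w)/4$, and so $|\nabla t||e_z|\le4|\eps'||\nabla t|^2\le C_*$. Hence $|I_3|\le o(1)\mu$, and $\mp\Lc_eF\ge\mu(1-C_*/k-o(1))>0$. This proves (ii).

\medskip
Adding a constant $c$ to $\eps$ adds $\pm c\chi(1+w)$ to $F^\pm$. Sard's theorem, applied to $F^\pm/(\chi(1+w))$, shows that (iii) holds on $\{\chi>0\}$ for almost every $c$. On $\{\chi=0\}$ it follows from (i).
\end{proof}

\subsection{The barriers force a handle}
The bracket $(\operatorname{ad}X_1)^{2M}V$ acts in the model as a non-zero constant multiple of $\partial_x$. Let $Z$ be the multiple of this bracket that acts as $\partial_x$. Consider the cylinder $\mathcal C=\{z\in\R^k:|z|^2\le2k\}\times[0,3]$ and the $k$-sphere
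$$\Sigma:\partial\mathcal C\to K,\qquad\Sigma(z,a)=\exp(aZ)\exp\Big(\sum_iz_iX_i\Big).$$
The map $\Sigma$ does not depend on $R$. Define also
$$J:\G\to\R^{k+1},\qquad J=\big(z,\ \max\{x-1,\ R^{-1/4}\rho-1\}\big).$$

\begin{lemma}\label{lem:link}
For large $R$ we have $F^->0$ on the image of $\Sigma$, and
$$J^{-1}(0)\subset\{F^+<0\}\cap\{\rho\le R^{1/4}\}.$$
The map $J\circ\Sigma$ is not null-homotopic in $\R^{k+1}\setminus\{0\}$.
\end{lemma}

\begin{proof}
At $\Sigma(z,a)$ we have $x=a$, $y=0$, and $\rho=0$. Hence
$$F^-=a-2+3\theta(4a^2\tau(t))-\eps(t).$$
This is at least $1/2$ if $a=0$, or $a=3$, or $t=1$, that is, on all of $\partial\mathcal C$. Moreover $J(\Sigma(z,a))=(z,a-1)$, and $(0,1)$ is an interior point of $\mathcal C$. This proves the first and last claims.

At a zero of $J$ we have $t=0$, $x\le1$, and $\rho\le R^{1/4}$, with equality in one of the two inequalities. If $x=1$, then $g^+=0$, because $2\tau(0)\ge1$. If $\rho=R^{1/4}$, then $\omega=0$. In both cases $F^+\le-1+\eps(0)+o(1)<0$.
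\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Fix $C_0$ and $M$, and take $m_0$ such that Proposition \ref{prop:barriers} holds for all $k\ge m_0-2$. We may assume that $\eta$ is small. Apply Lemma \ref{lem:pack} to the tubes $T_R$, with $R$ running over the large integers. We obtain $A$, points $p_j$, and tubes $T^j=p_jT_{R_j}$ with $R_j\to\infty$. Let $F_j^\pm$, $\Sigma_j$, $J_j$ be the objects constructed above for $R=R_j$, transported by the map $p\mapsto p_j\delta_{1/R_j}(p)$. Since $\bar B_2\subset p_jB_3$, Proposition \ref{prop:barriers} applies near $\bar B_2$.

\medskip
\emph{Construction of $E$.} Let $S_n^\pm$ be equal to $\{F_j^\pm>0\}$ in $T^j$ for $j\le n$, and to $H$ elsewhere. By parts (i) and (iii) of the proposition, $S_n^-\subset S_n^+$ are smooth domains near $\bar B_2$. Define
$$\xi_i^\pm=\frac{\nabla F_j^\pm}{\max\{|\nabla F_j^\pm|,1/i\}}\ \text{ in }T^j,\ j\le n,\qquad\xi_i^\pm=Y\ \text{ elsewhere}.$$
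By part (i) these fields are locally Lipschitz. They converge to the normal of $S_n^\pm$ at all non-characteristic boundary points, hence almost everywhere for the perimeter.

Where $|\nabla F_j^\pm|>1/i$, parts (i) and (ii) give $\mp\dv\xi_i^\pm\ge0$. At a zero of $\nabla F_j^\pm$, summing (ii) over an orthonormal basis gives $\mp\Delta F_j^\pm>0$. By compactness, the same holds on $\bar B_2\cap\{|\nabla F_j^\pm|\le1/i\}$ for large $i$. Almost everywhere on this set $\dv\xi_i^\pm=i\Delta F_j^\pm$, which again has the required sign.

Lemma \ref{lem:barrier} now gives a minimizer between $S_n^-$ and $S_n^+$. By Lemma \ref{lem:compact}, a subsequence of these converges to a minimizer $E$ in $B_2$. Up to null sets, $E$ agrees with $H$ outside the tubes, and
\begin{equation}\label{trapped}
\{F_j^->0\}\subset E\subset\{F_j^+>0\}\qquad\text{in }T^j\cap B_2,\ \text{ for all }j .
\end{equation}
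By Lemma \ref{lem:pack}, $E$ is $\eta$-close to $H$ along $A$.

\medskip
\emph{The points of $A$ are singular.} Let $\bar E\subset B_2$ be the support of the measure $\vol\res E$. It contains $\partial E$, and $\bar E\setminus\partial E$ is open. By \eqref{trapped} and Lemma \ref{lem:link}, for large $j$ the sphere $\Sigma_j$ lies in $\bar E$, and $J_j$ has no zero on $\bar E$. Therefore
\begin{equation}\label{essential}
\Sigma_j\text{ is not null-homotopic in }\bar E .
\end{equation}
Let $p\in A$. The sphere $\Sigma_j$ lies within distance $O(1/R_j)$ of $p_j$, so every neighborhood of $p$ contains infinitely many of these spheres. Hence $p\in\bar E$. By \eqref{essential}, $p$ is not an interior point of $\bar E$, so $p\in\partial E$.

Suppose that $\partial E\cap O$ is locally contractible for some open set $O\ni p$. A locally compact, locally contractible subset of a Euclidean space is a retract of one of its neighborhoods \cite[IV.8.12]{Dold}. Let $\pi$ be such a retraction onto $\partial E\cap O$. Let $B\subset O\cap B_2$ be a coordinate ball around $p$ on which $\pi$ is defined. The map equal to the identity on $B\cap\bar E$, and to $\pi$ on the rest of $B$, is continuous, because $\pi$ fixes $\partial E\cap B$. It takes values in $\bar E$. Composing it with a contraction of $B$ shows that every sphere in $B\cap\bar E$ is null-homotopic in $\bar E$. This contradicts \eqref{essential}.
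\end{proof}

\section{\textbf{Reversing the normal in the Engel group}}\label{sec:engel}

We use the model of \cite{BL}, with coordinates renamed $(x,\alpha,\beta,\gamma)$:
$$X=X_1=\partial_x,\qquad Y=X_2=\partial_\alpha+x\partial_\beta+\tfrac{x^2}2\partial_\gamma,\qquad X_3=\partial_\beta+x\partial_\gamma .$$
The notation of the last two sections is no longer in force. Here $q=\alpha$, the group $K$ is the $x$-axis, and $(\alpha,\beta,\gamma)$ are coordinates on $\G/K=\R^3$.

Let $Y(c)$ be the constant field obtained by setting $x=c$ in $Y$. For $|a|\le1$ put
$$Z_a=\frac12\int_{-1}^1Y(c-a)\,dc .$$
These constant fields commute with $X$ and $Y$, and $Z_a\alpha=1$, $Z_a\gamma>0$. Left translation by a point with first coordinate $a$ adds $a$ to $x$, acts affinely on $\R^3$, and preserves $Y$. So it carries $Z_a$ to $Z_0$.

\begin{proposition}\label{prop:lens}
Let $O\subset\R^3$ be a ball centered at $0$, and let $r>0$. There is an open set $S$ in the slab $\{|x|<3\}$, with $C^1$ boundary, such that:
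\begin{itemize}
\item[(i)] $S=H$ for $(\alpha,\beta,\gamma)$ outside a compact subset of $O$.
\item[(ii)] For $|a|\le1$, the field $Z_a$ is transversal to $\partial S$ and points into $S$. The normal $\nu_S$ has a $Z_a$-invariant unit extension that is divergence-free in the sense of distributions and continuous near each non-characteristic point of $\partial S$.
\item[(iii)] $\partial S\cap B_r\cap(\R\times O)$ contains smooth non-characteristic open pieces on which, respectively, $\nu_S=Y$, $\nu_S=-Y$, $\langle\nu_S,X\rangle>0$, and $\langle\nu_S,X\rangle<0$.
\end{itemize}
\end{proposition}

\begin{proof}
Throughout the proof $|x|\le3$.

\medskip
\emph{Step 1: a set with constant normal whose boundary contains a piece of $\{\gamma=0\}$.} Choose a smooth function $\omega$ on $\R^3$, equal to a negative constant outside a compact subset of $O$, with $\omega(0)>0$ and $|Y\omega|\le1/2$. Then $\mathcal K=\{|\alpha|\le\omega\}$ is a compact neighborhood of $0$ in $O$. Let $\zeta$ be smooth, with $\zeta=0$ on $(-\infty,0]$ and $\zeta'>0$ on $(0,\infty)$, and put
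$$\varphi=\zeta(\alpha-\omega)-\zeta(-\alpha-\omega).$$
On $\mathcal K$ the function $\varphi$ vanishes with its derivatives. Off $\mathcal K$ it has the sign of $\alpha$, and $Y\varphi>0$.

Take $\chi\in C_c^\infty(O)$ with $\chi\ge0$ and $\chi=1$ near $\mathcal K$. For a smooth function $g(\alpha,\beta)$ with $|g|\le1$, put
$$F=\varphi+c\chi\cdot(\gamma-g).$$
Fix $c>0$ so small that $Y\varphi>c(|\gamma|+1)|Y\chi|$ on the support of $d\chi$. Then $XF=0$ and
\begin{equation}\label{YF}
YF\ge c\chi\,Y(\gamma-g),\qquad\text{with strict inequality off }\mathcal K .
\end{equation}
For $g=0$ we get $YF\ge0$, with $YF>0$ off $\mathcal K$. It follows that $Z_aF>0$: off $\mathcal K$ by averaging, and on $\mathcal K$ because $Z_a\gamma>0$. The inequality $Z_aF>0$ persists when $g$ is small in $C^1$.

\medskip
\emph{Step 2: reversing the normal.} Take a small disc $D\subset\R^2$ around $0$, and $r'>0$, such that $\bar D\times[-r',r']$ lies in the interior of $\mathcal K$. Let $d\in C_c^\infty(D)$ be non-negative and not identically zero. For small $\mu>0$, the method of characteristics gives a smooth solution of
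$$2g_\alpha+g_\beta^2=\mu^2d^2$$
on a strip $|\alpha|\le\text{const}$ that contains the projection of $O$, with $g=0$ on the left edge. This solution is $O(\mu^2)$ in every $C^j$ norm, and
\begin{equation}\label{roots}
Y(\gamma-g)=\tfrac12(x-x_-)(x-x_+),\qquad x_\pm:=g_\beta\pm\mu d .
\end{equation}

We claim that $YF\ge0$ on $\{F=0\}$, except on the part of the graph $\gamma=g$ over $D$ where $x_-<x<x_+$. For $(\alpha,\beta)\notin D$ this follows from \eqref{YF} and \eqref{roots}. In $\bar D\times[-r',r']$ we have $F=c(\gamma-g)$, and off $\spt\chi$ we have $F=\varphi$. It remains to consider the zeros in $\spt\chi$ that lie over $\bar D$ and have $|\gamma|\ge r'$. For $\mu=0$ they form a compact set disjoint from $\mathcal K$, on which $YF>0$. Hence $YF>0$ at such zeros also for small $\mu$.

Thus $\{F>0\}$ has normal $-Y$ on the lens $x_-<x<x_+$, and normal $Y$ elsewhere.

\medskip
\emph{Step 3: tilting the lines that leave the lens.} Consider the surfaces
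$$\Sigma_\pm=\{(x_\pm,\alpha,\beta,g):(\alpha,\beta)\in D\}.$$
By \eqref{roots}, the horizontal vector $m_\pm X+Y$ is tangent to $\Sigma_\pm$, where
$$m_\pm=(\partial_\alpha+x_\pm\partial_\beta)x_\pm=\pm\mu d_\alpha+O(\mu^2).$$
Where $d=0$ its derivatives of first order vanish too, and $m_\pm=\frac12\partial_\beta(\mu^2d^2)=0$. On $\Sigma_\pm$ define
$$\kappa_\pm=\frac{2m_\pm}{1-m_\pm^2},\qquad T_\pm=X-\kappa_\pm Y,\qquad\nu_\pm=\frac{2m_\pm X+(1-m_\pm^2)Y}{1+m_\pm^2}.$$
The unit vector $\nu_\pm$ is orthogonal to $T_\pm$, and
\begin{equation}\label{angle}
\nu_\pm+Y=\frac{2}{1+m_\pm^2}(m_\pm X+Y)\quad\text{is tangent to }\Sigma_\pm .
\end{equation}

Through each point of $\Sigma_\pm$ draw the horizontal line with direction $T_\pm$, parametrized by $x$. The resulting map of $(x,\alpha,\beta)$ equals $(x,\alpha,\beta,g)$ where $d=0$. It tends smoothly to $(x,\alpha,\beta,0)$ as $\mu\to0$. So, for small $\mu$, the lines fill a smooth graph $\gamma=G_\pm(x,\alpha,\beta)$ over $[-3,3]\times D$. We have $G_\pm=g$ off $\spt d$, and $G_\pm\to0$ smoothly as $\mu\to0$.

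Extend $\kappa_\pm$ and $\nu_\pm$ so that they are constant along the lines. Put $\Phi=\gamma-G_\pm$ and $u=Y\Phi$. Then $X\Phi=\kappa_\pm u$, so the upper-graph has normal $\nu_\pm$ wherever $u>0$. We claim that
\begin{equation}\label{positive}
u>0\qquad\text{where }\pm(x-x_\pm)>0 .
\end{equation}
At a point of $\Sigma_\pm$, the independent vectors $T_\pm$ and $m_\pm X+Y$ are both tangent to the graph. Hence $u=0$ there, and the tangent space is $T\Sigma_\pm\oplus\R X$. This is also the tangent space of $\{\gamma=g\}$, so $\Phi$ and $\gamma-g$ have the same differential there. Next,
$$T_\pm u=X_3\Phi+Y(\kappa_\pm u)-\kappa_\pm Yu=X_3\Phi+u\,Y\kappa_\pm .$$
On $\Sigma_\pm$ this equals $X_3(\gamma-g)=\pm\mu d$. Finally, along each line $u$ is $C^2$-close to $x^2/2$, and so it is strictly convex. These three facts give \eqref{positive}.

We obtain $S$ from $\{F>0\}$ by replacing the graph of $g$ over $D$ with the graph of $G_+$ where $x\ge x_+$, and with the graph of $G_-$ where $x\le x_-$. The tangent spaces match along $\Sigma_\pm$, so $\partial S$ is $C^1$. The change is $C^1$-small, so (i) and the transversality in (ii) hold. Property (iii) holds if $D$ and $\mu$ are small: the normal is $-Y$ on the lens, it is $Y$ over $D\setminus\spt d$, and $m_+$ takes both signs.

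\medskip
\emph{Step 4: the divergence.} Every $Z_a$-line meets $\partial S$ exactly once. Let $\xi=Y$ on the lines that do not meet the graph over $D$. Let $\xi_\pm$ be the smooth $Z_a$-invariant extension of $\nu_\pm$ from the graph of $G_\pm$. Let $\Omega_\pm$ be the union of the $Z_a$-lines through the part $\pm(x-x_\pm)>0$ of that graph. On the open set formed by the lines that meet the graph over $D$, put
$$\xi=-Y+\uno_{\Omega_+}(\xi_++Y)+\uno_{\Omega_-}(\xi_-+Y).$$
Up to a null set, $\xi$ is a unit extension of $\nu_S$ with the stated continuity, and it equals $Y$ on the lines through the part over $D\setminus\spt d$. So it suffices to check that each term is divergence-free in this open set.

The divergence of a smooth field $\sin\vartheta\,X+\cos\vartheta\,Y$ is $(\cos\vartheta\,X-\sin\vartheta\,Y)\vartheta$. For $\xi_\pm$ this vanishes on the graph of $G_\pm$, because $\nu_\pm$ is constant in the direction $T_\pm$. By invariance it vanishes everywhere. By \eqref{angle}, the field $\xi_\pm+Y$ is tangent to the relative boundary $\Sigma_\pm+\R Z_a$ of $\Omega_\pm$, so there is no boundary term. This proves (ii).
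\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:engel}]
Let $O_n\subset\R^3$ be the ball of radius $1/n$. Let $S_n$ be given by Proposition \ref{prop:lens} for $O_n$ and $r=1/n$. Apply Lemma \ref{lem:pack}, with $\eta$ small, to the tubes $T_n=\R\times\bar O_n$. Let $E_n$ be equal to $p_jS_{n_j}$ in $T^j$ for $j\le n$, and to $H$ elsewhere.

In a slab that contains a neighborhood of $\bar B_2$, the boundary of $E_n$ is $C^1$ and $Z_0$ points into $E_n$ along it. So each $Z_0$-line meets this boundary exactly once. By Proposition \ref{prop:lens}(ii), applied near each boundary point, the $Z_0$-invariant extension $\xi$ of the normal is divergence-free.

Average the left translates of $\xi$ against smooth approximate identities. This gives smooth divergence-free horizontal fields of norm at most one on $B_2$, which converge to $\nu_{E_n}$ at all non-characteristic boundary points. By Lemma \ref{lem:barrier} with $S^-=S^+=E_n$, the set $E_n$ is a minimizer in $B_2$.

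By Lemma \ref{lem:compact}, the limit $E$ of the sets $E_n$ is a minimizer. By Lemma \ref{lem:pack}, it is $\eta$-close to $H$ along $A$. Every neighborhood of a point of $A$ contains one of the balls $p_jB_{1/n_j}$. So it contains pieces of $\partial E$ of the four kinds listed in Proposition \ref{prop:lens}(iii). This gives $A\subset\partial E$ and both assertions of the theorem. The last statement follows because an intrinsic upper-graph in a direction $X'\in V_1$ satisfies $X'\uno_E\ge0$.
\end{proof}

\end{document}
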